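# Finite-time blow-up for the inviscid and supercritical SQG equations with a smooth force

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth solutions of the surface quasi-geostrophic (SQG) equation on $\mathbb T^2$ that blow up in finite time. The force is arbitrarily small and is $C^\infty$ in space and time through the blow-up time. The result covers the inviscid equation and every supercritical dissipation $\Lambda^\beta$, $\beta<1$. It also covers the inviscid and supercritical cases of every generalized SQG equation strictly between 2D Euler and SQG.

## 1. Introduction

On $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, with $\Lambda=(-\Delta)^{1/2}$, consider
$$
\partial_t\theta+u[\theta]\cdot\nabla\theta+\nu\Lambda^\beta\theta=f,\qquad u[\theta]=\nabla^\perp\Lambda^{\alpha-2}\theta .\tag{1.1}
$$
The case $\alpha=1$ is SQG and $\alpha=0$ is 2D Euler. The dissipation is critical when $\beta=\alpha$ and supercritical when $\beta<\alpha$. The question of singularity formation goes back to Constantin, Majda and Tabak [4].

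**Known regularity results.** Critical SQG is globally regular [2, 14], also with a steady force [5]. So are the critical equations with $\alpha<1$ [3]. Global regularity extends to logarithmically supercritical equations, by Dabkowski–Kiselev–Silvestre–Vicol [10] and Lazar–Xue [16], among others. In the supercritical range one has eventual regularity (see [16]) and, for SQG, regularity when $\beta$ is close to $1$ depending on the data [9]. One also has the Constantin–Wu criterion: an SQG solution bounded in $C^\gamma$, $\gamma>1-\beta$, is smooth [6].

**Known singularity results.** For inviscid SQG, He and Kiselev [12] proved that some solutions either blow up or grow exponentially. For some $\alpha<1$, blow-up is known on the half-plane, where the boundary is essential [15, 22]. The closest result is that of Córdoba, Domínguez, Lucas-Manchón and Martínez-Zoroa [7]. They obtain blow-up on $\mathbb R^2$ for $\nu=0$ and $1<\alpha<2$, with a force in $L^1_tH^s$ for $s$ slightly above the well-posedness threshold. Their mechanism does not reach SQG.

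Blow-up with a smooth force, or no force, is known for the porous media and 3D Euler equations [1, 8, 11, 18, 21]. Those proofs use amplification of short waves, which the odd symbol in (1.1) prevents (see [7]).

**Theorem 1.** *Let $0<\beta<\alpha\le1$, $\nu\ge0$, $0<\gamma<\alpha-\beta$, $m\in\mathbb N$ and $\varepsilon>0$. There are a time $T_*\in(0,\varepsilon)$, a force $f\in C^\infty([0,\infty)\times\mathbb T^2)$ vanishing for $t\ge T_*$, and a solution $\theta\in C^\infty([0,T_*)\times\mathbb T^2)$ of (1.1) such that*
$$
\|f\|_{C^m_{t,x}}<\varepsilon,\qquad \sup_{t<T_*}\|\theta(t)\|_{C^\gamma}<\varepsilon,\qquad \limsup_{t\uparrow T_*}\|\nabla\theta(t)\|_{L^\infty}=\infty .
$$

To my knowledge this is the first blow-up theorem for smooth finite-energy solutions of SQG with a smooth force, with or without dissipation. It shows that no argument that tolerates a smooth force can improve the logarithms in [10, 16] to a power, or lower the exponent $1-\beta$ in [6]. The force is essential to the proof, and the case $f=0$ is not settled here.

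**Mechanism.** The solution is a sum of nearly parallel oscillating layers. The finest one is locally a Kolmogorov flow $a\cos(k\cdot x)$. A wave vector $P$ is unstable for this flow when $|P|$ is slightly less than $|k|$. The shear of the preceding layer pushes $|P|$ through $|k|$, and the amplitude of the mode then obeys $\dot B=-\Gamma tB$.

The mode therefore starts smaller than any inverse power of the frequency, which a smooth force can supply. It peaks, is Landau damped, and leaves a wave in its critical layers. We call this a *pulse*. Shear then stretches that wave into the next layer. Each pulse loses amplitude. To reach every $\beta<\alpha$, we fire two pulses in quick succession and then stretch both new layers together for much longer.

Layer cascades with high-order corrections and a force absorbing the remainder are due to Córdoba and Martínez-Zoroa [8]; see also [1]. Stretching by shear is used in [7]. The instability of Kolmogorov flow [17] and Landau damping of shear-flow modes (see [19]) are classical. A cascade of SQG filament instabilities was observed numerically in [20]. Treating phases as independent variables is standard in geometric optics, and smoothing after each step is Nash's device.

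## 2. Multiphase calculus

### 2.1. Notation

Everything depends on a large parameter $\lambda$ and on an input datum (a *state*, defined in §5). All constants are uniform in both. All scales lie between fixed powers of $\lambda$.

- $X\prec Y$, or $X=O_\prec(Y)$, means $|X|\le C_\epsilon\lambda^\epsilon Y$ for every $\epsilon>0$. We write $X\approx Y$ if $X\prec Y\prec X$.
- $X\ll Y$, or $X=o(Y)$, means $|X|\le C\lambda^{-c}Y$ for some $c>0$. We write $X\simeq Y$ if $X=(1+o(1))Y$.
- A smooth function is *moderate* if each derivative is bounded by some power of $\lambda$. It is *negligible* if each derivative is $O(\lambda^{-A})$ for all $A$.

### 2.2. Profiles

A *profile* is a smooth function of $(t,x,z_1,\dots,z_n)$, with $z_j\in\mathbb T$. We write $\partial_j=\partial_{z_j}$. A profile has *order $j$* if it is independent of $z_{j+1},\dots,z_n$, and $\mathbb E_j$ denotes the average over those variables. The *levels* of $F$ are $F_0=\mathbb E_0F$ and $F_j=(\mathbb E_j-\mathbb E_{j-1})F$.

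Fix real moderate *phases* $\phi_j$ of order $j-1$. For $\vartheta\in\mathbb T^n$ put
$$
Z_j^\vartheta=\phi_j(t,x,Z^\vartheta_1,\dots,Z^\vartheta_{j-1})+\vartheta_j,\qquad F^\vartheta(t,x)=F(t,x,Z^\vartheta(t,x)).
$$
The function $F^0$ is the *realization* of $F$. Points of the form $(x,Z^0_1,\dots,Z^0_{n-1})$ are called *physical*.

The map $(t,x,\vartheta)\mapsto(t,x,Z^\vartheta)$ is a diffeomorphism, and it and its inverse are moderate. Hence derivatives in $(t,x)$ and Fourier multipliers in $x$ act exactly on profiles, by acting on each $F^\vartheta$. Write $d_t$ and $\nabla$ for the derivatives so obtained, and $k_j=\nabla\phi_j$. For $D=d_t+v\cdot\nabla$ we have
$$
\nabla=\partial_x+\sum_jk_j\partial_j,\qquad D=\partial_t+v\cdot\partial_x+\sum_j(D\phi_j)\partial_j .\tag{2.1}
$$
The operators $d_t$, $\nabla$ and the multipliers preserve moderate and negligible profiles. They commute with $\mathbb E_j$, which is the average over $\vartheta_{j+1},\dots,\vartheta_n$. On profiles of order $j$ they commute with $\partial_j=\partial_{\vartheta_j}$.

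An *approximate solution* is a real moderate profile $\theta$ such that $d_t\theta+u[\theta]\cdot\nabla\theta+\nu\Lambda^\beta\theta$ is negligible. Its realization solves (1.1) with a negligible force.

### 2.3. Regular profiles

Fix *bandwidths* $\mu_0,\Delta_1,\dots,\Delta_n\ge1$. Fix also a *time scale* $\langle t\rangle$, of the form $t+\tau$ or $(t^2+\tau^2)^{1/2}$, so that $\int dt/\langle t\rangle\prec1$. The *normalized derivatives* are $\langle t\rangle\partial_t$, $\mu_0^{-1}\partial_x$ and $\Delta_j^{-1}\partial_j$. A profile is *regular* if, for one exponent $C$, its normalized derivatives of all orders are $\prec\lambda^C$.

Distances are measured by $\max(\mu_0|x|,\Delta_j|z_j|)$, and $K^r$ is the closed $r$-neighbourhood of $K$. "Near $K$" means on $K^r$ for some $r>0$ independent of $\lambda$. We use four elementary principles.

**(I) Interpolation.** If $F$ is regular and $F\prec Y$ near $K$, then all normalized derivatives of $F$ are $\prec Y$ near $K$. This is the Landau–Kolmogorov inequality on normalized cubes. The bound $Y$ may vary on the time scale. In particular, powers of $|F|$ are regular near a set where $|F|\approx Y$.

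**(II) Approximation.** Suppose $F$ is moderate and, for every $A$, lies within $O(\lambda^{-A})$ of a regular profile in sup norm. Then $F$ is regular, by the same inequality. Likewise, a moderate $F$ with $\sup|F|=O(\lambda^{-A})$ for all $A$ is negligible.

**(III) Diagonal choice.** Suppose profiles $F^{(m)}$ satisfy countably many power bounds with exponents independent of $m$. Suppose each derivative of their residual is $O_m(\lambda^{C-cm})$, with $C$ depending only on the derivative. Let $m=m(\lambda)\to\infty$ slowly enough. Then the bounds hold with a loss of at most $\log\lambda$, and the residual is negligible.

**(IV) Gluing.** Suppose two moderate functions solve (1.1) with negligible forces on $[t_0,t_0+\lambda^{-C}]$ and differ negligibly at $t_0$. Their difference $d$ satisfies
$$\tfrac{d}{dt}\|d\|_{L^2}\le\lambda^{C'}\|d\|_{L^2}+\text{negligible}.$$
By Gronwall's inequality and interpolation, $d$ is negligible on an interval of length $\lambda^{-C''}$. A partition of unity in time therefore joins the two functions with a negligible force.

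### 2.4. Layered profiles

A *layered profile* consists of a real regular $\theta$, regular phases, scales $a_j,\lambda_j$, and time-independent closed sets $K_1\supset\dots\supset K_n$. Membership in $K_j$ depends only on $(x,z_1,\dots,z_{j-1})$. For $j\ge1$ put
$$
\mu_j=\lambda_j\Delta_j,\qquad v_j=a_j\lambda_j^{\alpha-1},\qquad S_j=a_j\lambda_j^\alpha .
$$
Put $\lambda_0=a_0=v_0=\mu_0$ and $\Delta_0=1$, and let $K_0$ be the whole space. We require $\theta_0\prec a_0$ and, for $j\ge1$,
$$
\theta_j\text{ is negligible off }K_j,\qquad \partial_j\theta_j\prec a_j,\qquad |k_j|\approx\lambda_j\text{ near }K_j,\qquad \mu_{j-1}\ll\lambda_j .
$$
Near $K_j$, applying $\nabla$ to a regular profile of order $j$ costs a factor $\mu_j$. Changing $\phi_j$ away from $K_j$ changes the realization negligibly, because the sets are nested. We write $u_j=u[\theta_j]$ and
$$\theta_n=2\operatorname{Re}(c_ne^{iz_n})+\mathbb H\theta_n,$$
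where $\mathbb H$ projects onto the harmonics $e^{ilz_n}$ with $|l|\ge2$.

**Lemma 2.** *Let $\mathfrak m$ be a Fourier multiplier whose symbol is smooth and homogeneous of degree $s$ on $\mathbb R^2\setminus\{0\}$. Let $G\prec Y$ and the real profile $\phi$ be regular of order $j$. Suppose $G$ is negligible off $K\subset K_j$, and $|\nabla\phi|\approx\kappa\gg\mu_j$ near $K$. Then $\mathfrak m(Ge^{i\phi})=G^\sharp e^{i\phi}$, where $G^\sharp$ is regular and negligible off $K$. Near $K$,*
$$G^\sharp=\mathfrak m(\nabla\phi)G+O_\prec(Y\kappa^{s-1}\mu_j).$$

*Proof.* This is the usual expansion of a multiplier on an oscillating function (cf. [13]). Cut $G$ off near $K$ and fix $t,\vartheta$. Near the support, $\nabla^mG\prec Y\mu_j^m$ and $\nabla^{m+1}\phi\prec\kappa\mu_j^m$.

Fix a small $\epsilon>0$. By nonstationary phase, frequencies outside $[\lambda^{-\epsilon}\kappa,\lambda^\epsilon\kappa]$ contribute negligibly, so we may truncate $\mathfrak m$ smoothly to that range. Its kernel is then negligible for $|y|>\lambda^{2\epsilon}/\kappa$. For smaller $y$, the $m$-th $y$-derivatives of
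$$\mathcal G(y)=G(x+y)e^{i(\phi(x+y)-\phi(x)-y\cdot\nabla\phi(x))}$$
are $\prec Y(\kappa\mu_j)^{m/2}$. Since $\epsilon$ is arbitrary, Taylor's formula gives
$$
G^\sharp=\sum_{|\mathbf a|<m}\frac{(-i)^{|\mathbf a|}}{\mathbf a!}\,\partial^{\mathbf a}\mathfrak m(\nabla\phi)\,\partial^{\mathbf a}\mathcal G(0)+O_\prec\big(Y\kappa^s(\mu_j/\kappa)^{m/2}\big).
$$
Each term is a regular profile, negligible off $K$, of size $\prec Y\kappa^s(\mu_j/\kappa)^{\lceil|\mathbf a|/2\rceil}$. Apply (II). ∎

By Abel summation and the logarithmic bound for Dirichlet kernels, a multiplier $q(l)$ on $\mathbb T$ supported in $|l|\le\lambda^C$ satisfies
$$
\|q\|_{L^\infty\to L^\infty}\prec\sup|q|+\sum_l|q(l+1)-q(l)|.\tag{2.2}
$$
Let $F=\sum_{l\ne0}\hat F(l)e^{ilz_j}\prec Y$ be regular, of level $j\ge1$, and negligible off $K_j$. The modes $|l|>\lambda^\epsilon\Delta_j$ are negligible. Apply Lemma 2 to the others, with $\phi=l\phi_j$. It follows that $\mathfrak mF$ is regular and negligible off $K_j$, and that for $s\le0$
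$$
\mathfrak mF=\sum_l\mathfrak m(lk_j)\hat F(l)e^{ilz_j}+O_\prec(Y\lambda_j^{s-1}\mu_{j-1}),\qquad \mathfrak mF\prec Y\lambda_j^s.\tag{2.3}
$$
Similarly $\Lambda^\beta F\prec\mu_j^\beta Y$. These estimates are local in $(x,z_1,\dots,z_{j-1})$. For level $0$, Bernstein's inequalities give $u[F]\prec Y$ and $\Lambda^\beta F\prec\mu_0^\beta Y$.

For a unit vector $e$ define the *shear* $s_e[v]=e^\perp\cdot(\nabla v+\nabla v^T)e$. We have $u_0\prec\mu_0$ and $\nabla u_0\prec\mu_0^2$. For $j\ge1$ and $e=\pm k_j/|k_j|+o(1)$, (2.3) applied to $\theta_j$ and $\nabla\theta_j$ gives
$$
u_j\prec v_j,\qquad\nabla u_j\prec S_j,\qquad s_e[u_j]=-|k_j|^\alpha|\partial_j|^\alpha\theta_j+o(S_j).\tag{2.4}
$$

### 2.5. Two transported covectors

Let $D=d_t+v\cdot\nabla$ with $\nabla\cdot v=0$. Suppose $D\phi=g$ and $D\phi'=0$. Write
$$k=\nabla\phi,\qquad k'=\nabla\phi'=rk+pk^\perp,\qquad h=k^\perp\cdot k'=p|k|^2.$$
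From $Dk=-(\nabla v)^Tk+\nabla g$ and $Dk'=-(\nabla v)^Tk'$ one computes
$$
Dh=r\,\nabla^\perp g\cdot k+p\,\nabla g\cdot k,\qquad Dr=-p\,s_{k/|k|}[v]+\frac{\nabla g\cdot(pk^\perp-rk)}{|k|^2}.\tag{2.5}
$$

## 3. Stretching

Take a layered profile at $t=0$ and a time $T>0$. For $1\le j<n$, call the pair of levels $(j,j+1)$ *link $j$*, and put $h_j=k_j^\perp\cdot k_{j+1}$. Suppose we are given *ages* $\tau_0\ge\dots\ge\tau_{n-1}$ and numbers $H_j\approx\lambda_{j+1}/(v_j\tau_j)$ such that $h_j\prec H_j$ near $K_{j+1}$.

Link $j$ is *frozen* if $T\ll\tau_j$. It is *active* if $S_j\tau_j\gg1$ and, near $K_{j+1}$,
$$
\begin{gathered}
\partial_j\theta_j\ll a_j,\qquad \big||\partial_j|^\alpha\theta_j\big|\simeq a_j,\qquad |k_j|\simeq\lambda_j,\qquad |k_{j+1}|\simeq\lambda_{j+1},\\
|h_j|\simeq H_j,\qquad h_j\,(k_j\cdot k_{j+1})\,|\partial_j|^\alpha\theta_j>0 .
\end{gathered}\tag{3.1}
$$
Outside (3.1), the scales $a_j,\lambda_j$ matter only up to $\approx$.

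Assume that the top zero, one or two links are active and that all others are frozen. For active $j$ let $\lambda_{j+1}$ evolve by
$$
\frac d{dt}\frac{\lambda_{j+1}}{\lambda_j}=H_ja_j\lambda_j^{\alpha-2},\tag{3.2}
$$
and keep the other frequencies constant. The scales $\mu_j,v_j,S_j$ evolve accordingly. For every link,
$$
\lambda_{j+1}(t)\approx\lambda_{j+1}(0)(1+t/\tau_j)\approx H_jv_j(0)(t+\tau_j).\tag{3.3}
$$
For the upper of two active links this uses $\int_0^t(1+s/\tau_{j-1})^{\alpha-2}ds\approx\min(t,\tau_{j-1})$. Assume finally that on $[0,T]$
$$
T\ll\tau_0\le\mu_0^{-2},\qquad S_1\ll\dots\ll S_{n-1},\qquad \Delta_{j-1}\Delta_ja_j\ll a_{j-1}\ \ (1\le j\le n),\qquad \mu_n^\beta T\ll1.\tag{3.4}
$$

**Proposition 3.** *After changing the phases away from the $K_j$, the profile extends to a layered approximate solution on $[0,T]$, with time scale $\langle t\rangle=t+\min(T,\tau_{n-1})$. It has the following properties.*

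*(a) $\theta_0(t)-\theta_0(0)\prec\mu_0^3T$, and $\partial_j(\theta_j(t)-\theta_j(0))\ll a_j$ for $j\ge1$.*

*(b) Near $K_j$, $|k_j(t)|/\lambda_j(t)\simeq|k_j(0)|/\lambda_j(0)$. The bounds $h_j\prec H_j$ persist, and so does (3.1) for active links. Each $\phi_j$ is supported near $K_j$, and its sup norm is at most the given one.*

*(c) With $D=d_t+u[\theta]\cdot\nabla$, both $\mu_0u[\theta]$ and, near $K_j$, $\Delta_jD\phi_j$ are $\ll1/\langle t\rangle$. In particular, a physical point of $K_n$ carried by the flow moves a distance $o(1)$.*

*(d) $\partial_n\mathbb H\theta_n\prec\sup|\partial_n\mathbb H\theta_n(0)|+\Delta_{n-1}\Delta_na_n^2/a_{n-1}$.*

*Proof.* Let $\kappa=\lambda^{-c_1}$ with $c_1>0$ small. Consider real regular $w$ with each $w_j$ negligible off $K_j$. Write $[w]\prec Y$ if
$$w_0\prec Y\kappa^na_0,\qquad \partial_jw_j\prec Y\kappa^{n-j}a_j\quad(j\ge1).$$
Fix $w$ with $[w]\prec\kappa$ and put $\theta=\theta(0)+w$. Below, $c_0>0$ depends on the exponents in the hypotheses but not on $c_1$. Note that $v_i/v_l\le a_i/a_l$ for $l<i$, and that $\Delta_l/v_l$ and $\Delta_l/a_l$ increase with $l$.

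*Step 1: the phases.* We solve successively
$$d_t\phi_j+u_{<j}\cdot\nabla\phi_j=0\quad\text{near }K_j$$
with the given initial values. Suppose $\phi_1,\dots,\phi_j$ have been built and satisfy (b), so that $u_0,\dots,u_j$ are defined. Let $1\le i\le j$. For $1\le l<i$, (3.3) gives, near $K_i$,
$$
|\sin\angle(k_l,k_i)|\prec\sum_{l\le m<i}\frac1{S_m(t+\tau_m)}.\tag{3.5}
$$
Let $G\prec Y$ be regular of order $i$. Since $k_i^\perp\cdot k_i=0$, (2.1) and (3.5) give, near $K_i$,
$$
\nabla^\perp G\cdot k_i\prec\frac{Y\lambda_i\Delta_{i-1}}{v_{i-1}(t+\tau_{i-1})}.\tag{3.6}
$$
Taking $G=\Lambda^{\alpha-2}\theta_i\prec v_i/\lambda_i$, we get
$$
g_i:=u_i\cdot k_i\prec\frac{\Delta_{i-1}v_i}{v_{i-1}\langle t\rangle}\ll\frac1{\Delta_i\langle t\rangle}.\tag{3.7}
$$
For $1\le l<i$, split $k_l$ along $k_i$ and $k_i^\perp$. The first part contributes $\prec\frac{v_i}{v_l}\frac{S_l}{S_{i-1}}\frac{\mu_{i-1}}{\lambda_i\langle t\rangle}$ to $u_i\cdot k_l$. Bounding the second by (3.5), we find
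$$
u_i\cdot k_l\prec\frac{a_i}{a_l}\Big(\frac1{t+\tau_l}+\frac{\lambda^{-c_0}}{\langle t\rangle}\Big).\tag{3.8}
$$

Let $D_j=d_t+u_{\le j}\cdot\nabla$, so that $D_j\phi_l=\sum_{i=l}^ju_i\cdot k_l$ near $K_l$. Write $D_j-\partial_t$ in terms of normalized derivatives. By (2.1), (3.4), (3.7) and (3.8), its coefficients are regular and $\ll1/\langle t\rangle$. Its flow therefore differs from the identity by $o(1)$, together with all normalized derivatives. So $\phi_{j+1}$ exists and is regular near $K_{j+1}$. We extend it by a regular cutoff.

We now check (b) for $\phi_{j+1}$. For $j=0$ it follows from $\nabla u_0\ll1/T$. For $j\ge1$ use (2.5) with $k=k_j$, $k'=k_{j+1}$ and $g=g_j$. Put $X=|h_j|/H_j+|k_{j+1}|/\lambda_{j+1}$. Apply (3.6) to $g_j$, and use (3.3) and $\Delta_{j-1}v_j(0)\le v_{j-1}$; here $v_{j-1}$ is constant in time because $j\le n-1$. Also use the bound $\nabla g_j\ll\lambda_j/\langle t\rangle$. This gives
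$$
D_jh_j\ll\frac{X\min(H_j,\lambda_j\lambda_{j+1})}{\langle t\rangle},\qquad
D_jr=-p\,s_{k_j/|k_j|}[u_1+\dots+u_j]+o\Big(\frac{X\lambda_{j+1}}{\lambda_j\langle t\rangle}\Big).
$$
Integrate along characteristics under the bootstrap assumption $X\le\lambda^{c'}$, with $c'$ small. First, $h_j$ changes by $o(H_j)$. There are now two cases.

- If the link is frozen, the main term of $D_jr$ is $\prec H_jS_j/\lambda_j^2\approx\lambda_{j+1}/(\lambda_j\tau_j)$. So $r$ and $p$ both change by $o(\lambda_{j+1}/\lambda_j)$.
- If the link is active, (2.4) and (3.1) show that the main term has the sign of $r$ and has modulus $\simeq H_ja_j\lambda_j^{\alpha-2}$. By (3.2), $|r|\simeq\lambda_{j+1}/\lambda_j$. Moreover $p\ll|r|$, because $S_j\tau_j\gg1$.

In both cases $X\prec1$. This closes the bootstrap and proves (b). Property (c) is the bound on the coefficients of $D_n$.

*Step 2: the residual.* Put $\mathcal R(\theta)=(d_t-\partial_t)\theta+u[\theta]\cdot\nabla\theta+\nu\Lambda^\beta\theta$. Up to negligible terms, $\mathcal R=\nu\Lambda^\beta\theta+\sum_{i,j}R_{ij}$, where
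$$
R_{ij}=u_i\cdot\partial_x\theta_j+\sum_{1\le l\le\min(i,j)}(u_i\cdot k_l)\,\partial_l\theta_j .
$$
Let $m=\max(i,j)$. The profile $R_{ij}$ has order $m$ and is negligible off $K_m$.

If $i\ne j$, then $R_{ij}$ is of level $m$, and $\partial_m$ falls only on $\theta_m$. So $\partial_mR_{ij}$ obeys the same estimates as $R_{ij}$. By (3.4), (3.7) and (3.8), each term is $\prec\lambda^{-c_0}a_m/\langle t\rangle$, except possibly the term with $l=j<i$ when link $j$ is active. For that term, (3.1) gives $\partial_j\theta_j\prec(\lambda^{-c_0}+\kappa^{n-j+1})a_j$ near $K_i$. So it is $\prec(\lambda^{-c_0}+\kappa^{n-i+2})a_i/\langle t\rangle$.

If $i=j\ge1$, then
$$R_{jj}\prec\frac{\Delta_{j-1}a_j^2}{a_{j-1}\langle t\rangle}.$$
By (3.4), its level $l\le j$ is $\prec\lambda^{-c_0}a_l/\langle t\rangle$, even after applying $\partial_l$. The dissipation and $R_{00}$ obey the same bounds.

Choose $c_1\le c_0/(n+2)$ and set $\Psi(w)=-\int_0^t\mathcal R(\theta(0)+w)$. We have shown that
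$$[w]\prec\kappa\ \Longrightarrow\ [\Psi(w)]\prec\kappa^2.\tag{3.9}$$

*Step 3: contraction.* Steps 1 and 2, and Lemma 2, are unchanged if $w$ depends regularly on an extra parameter $y\in[0,1]$. In that case $\Psi(w)$ is regular in $y$ too. Suppose $[w],[w']\prec\kappa$ and $[w'-w]\prec Y\kappa$, with $Y\le1$. Apply (3.9) to $w_y=w+y(w'-w)/Y$. By (I), $[\partial_y\Psi(w_y)]\prec\kappa^2$. Integrating over $0\le y\le Y$ gives $[\Psi(w')-\Psi(w)]\prec Y\kappa^2$.

Hence the iterates $w^{(0)}=0$, $w^{(m+1)}=\Psi(w^{(m)})$ satisfy $[w^{(m+1)}-w^{(m)}]\prec\kappa^{m+2}$. The residual of $\theta(0)+w^{(m)}$, with its own phases, is $\partial_t(w^{(m)}-w^{(m+1)})$. Now apply (III).

The first bound in (a) follows from $\mathbb E_0\mathcal R=\partial_x\cdot\mathbb E_0(u[\theta]\theta)+\nu\Lambda^\beta\theta_0$. For (d), note that every level-$n$ term other than $R_{nn}$ is linear in $\theta_n$ and commutes with $\mathbb H$. Step 2 then gives (d) for each iterate, by induction. ∎

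## 4. The pulse

Let $\theta$ be a solution given by Proposition 3, with $n\ge4$. Translate time so that the pulse will be centred at $t=0$. Evaluate all scales at that time, and let $1/\omega$ be the value of the time scale there. Let $S=S_n$, and let $\delta\ll1$ satisfy $S_{n-1}\approx\delta^2S$. Put
$$\tau=\frac1{\delta S},\qquad t_p=\delta^{-1/2}\tau .$$
Assume that $\theta$ is defined for $|t|\le2t_p$. For some $E\gg1$ and a target amplitude $a'$, assume
$$
\begin{gathered}
\Delta_n\le E,\qquad E\mu_0\le\delta^{-1/10},\qquad (\lambda_n/\delta^2)^\beta\prec\omega\prec\delta^{10}S,\qquad a'\le\delta^{10}a_n,\qquad \partial_n\mathbb H\theta_n\prec\delta^2a_n,\\
(E\Delta_{j-1})^2\le(\lambda_j/\lambda_{j-1})^\alpha\ \text{ for }1\le j\le n,\text{ with an extra factor }\delta^{10}\text{ on the right for }j=n-1,n.
\end{gathered}\tag{4.1}
$$
Write $\xi=(x,z_1,\dots,z_{n-1})$ and $z=z_n$. Assume that at $t=0$ there is a physical point $\xi_*$, the *marked point*, where
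$$
A_*:=2|c_n|\approx a_n,\qquad\big||\partial_{n-1}|^\alpha\theta_{n-1}\big|\approx a_{n-1},\qquad\sin\angle(k_{n-1},k_n)=o(1).\tag{4.2}
$$
Let $k_*=k_n(0,\xi_*)$.

**Proposition 4.** *Multiply $\mu_0,\Delta_1,\dots,\Delta_{n-1}$ by $E$, and set $\Delta_n=1/\delta$, $\Delta_{n+1}=1$. After a bounded shift of $z_n$ that preserves the realization, there are a phase $\phi_{n+1}\prec\lambda_n$ and an approximate solution $\theta+w$ on $|t|\le2t_p$ with the following properties.*

*(a) $w$ is negligible for $t\le-t_p$. Moreover $w\prec a'$, $\nabla w\prec a'\lambda_n\delta^{-3/2}$, and $\partial_jw_j\ll a_j$ for $1\le j\le n$. The shift changes $k_n$ by $o(\lambda_n)$ and $h_{n-1}$ by $o(H_{n-1})$.*

*(b) At $t=t_p$ the profile is layered with $n+1$ levels and $a_{n+1}=a'$. Link $n$ is active, with*
$$a_n=A_*,\quad \lambda_n=|k_*|,\quad H_n=\lambda_n^2/\sqrt2,\quad\tau_n=t_p,\quad\lambda_{n+1}=H_nv_nt_p .$$

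*(c) At $t=t_p$ the new level satisfies $|\partial_{n+1}\theta_{n+1}|\le2a'$ and $\partial_{n+1}\mathbb H\theta_{n+1}\prec\delta^6a'$. At some physical point, $2|c_{n+1}|\simeq a'$.*

*Proof.*

### Step 1: the background

Choose a bounded real $\psi(\xi)$, regular for the old bandwidths, that equals $\arg c_n(0,\xi)$ wherever $|c_n(0,\xi)/c_n(0,\xi_*)-1|\le\frac12$. Replace $\phi_n$ by $\phi_n+\psi$ and $\theta(\cdot,z)$ by $\theta(\cdot,z-\psi)$. Because the old $\Delta_n$ is at most $E$, the result is regular for the new bandwidths, which we use from now on. The claims about the shift follow from $\nabla\psi\prec\mu_{n-1}$, (3.3) and (3.6).

By (4.1),
$$
\frac{\mu_{n-1}}{\lambda_n}\le\delta^{10},\qquad \Delta_l\Big(\frac{\lambda_l}{\lambda_j}\Big)^{\alpha/2}S_j\prec\delta^2S\quad(0\le l<j\le n).\tag{4.3}
$$
Let $D=d_t+u[\theta]\cdot\nabla$. By Proposition 3(c), the normalized coefficients of $D-\partial_t$ are $\prec\omega/\delta\prec\delta^9S$.

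Let $\mathcal B_r$ be the ball of radius $r$ about $\xi_*$. Put $k=k_n$, $A=2|c_n(0,\xi)|$ and $s=s_{k/|k|}[u_{<n}]$. These three profiles are regular for the old bandwidths, so on $\mathcal B_1$ they are constant up to relative errors $o(1)$. By (2.4) and (4.2), $|s|\approx\delta^2S$. By (4.1) and (2.3), for $|t|\le2t_p$ we have on $\mathcal B_1$
$$
\nabla\theta=-A\sin z\;k+O_\prec(\delta^2a_n\lambda_n),\qquad u_n=-A|k|^{\alpha-2}\sin z\;k^\perp+O_\prec(\delta^2v_n).\tag{4.4}
$$

### Step 2: a phase that crosses neutral stability

Let $P_*=(k_*-\operatorname{sgn}(s)\,k_*^\perp)/\sqrt2$. At $t=0$, the quadratic equation $|P_*+Gk_{n-1}|=|k|$ has a regular root $G(\xi)=o(\lambda_n/\lambda_{n-1})$ on $\mathcal B_1$. This is because $P_*$ makes an angle $\pi/4+o(1)$ with the line of $k_{n-1}$. On $\mathcal B_{3/4}$ solve
$$
d_t\chi+u_{<n}\cdot\nabla\chi=0,\qquad \chi(0,\xi)=P_*\cdot(x-x_*)+\int_{z_{n-1,*}}^{z_{n-1}}G\,dz_{n-1}.
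$$
The coefficients of this equation are the $z$-averages of those of $D$. So $\chi$ is regular of order $n-1$, as in §3.

Write $P=\nabla\chi=rk+pk^\perp$. At $t=0$ we have $P=P_*+Gk_{n-1}+O_\prec(\lambda_n\mu_{n-2}/\lambda_{n-1})$. Hence the initial values satisfy
$$r_0^2+p_0^2=1+O_\prec(\delta^2),\qquad r_0\simeq|p_0|\simeq2^{-1/2},\qquad p_0s_0<0 .$$
Apply (2.5) with $v=u_{<n}$ and $g=\mathbb E_{n-1}D\phi_n\prec\omega$. Since $\omega t_p/\delta\prec\delta^7$, we get
$$p=p_0+O_\prec(\delta^2),\qquad r=r_0-p_0s_0t+O_\prec(\delta^2).\tag{4.5}$$
Here $s_0t\prec\delta^{1/2}$. Define the functions of $\xi$
$$
\Omega=-A|k(0)|^\alpha p_0,\qquad \Gamma=-(2-\alpha)|\Omega|\,r_0p_0s_0 .
$$
Then $|\Omega|\approx S$ and $0<\Gamma\approx\tau^{-2}$. By (4.4),
$$D\chi=u_n\cdot P=\Omega\sin z+O_\prec(\delta^2S).\tag{4.6}$$
Cut off $\chi$ and $\Omega$ outside $\mathcal B_{1/2}$, and set
$$\Phi=\Omega t\sin z,\qquad\phi_{n+1}=\chi-\Phi,\qquad z'=z_{n+1}.$$
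On $\mathcal B_{1/2}$,
$$k_{n+1}=P-\Omega t\cos z\;k+o(\lambda_n).\tag{4.7}$$

### Step 3: a class of perturbations

Use the time scale $\langle t\rangle=(t^2+\tau^2)^{1/2}$. A statement holds *at outer times* if, for every $\epsilon>0$, it holds for $\lambda^\epsilon\tau\le|t|\le2t_p$. A bound $X\prec Y$ holds *at inner times* if for every $\epsilon'>0$ there is $\epsilon>0$ such that $|X|\le C\lambda^{\epsilon'}Y$ for $|t|\le\lambda^\epsilon\tau$. A bound that holds at both inner and outer times holds at all times.

Let $\mathcal X$ consist of the moderate finite sums
$$w=\bar w+\sum_{l\ne0}W_le^{ilz'}=\bar w+\sum_{l\ne0}\widetilde W_le^{il(z'+\Phi)},$$
with $\bar w$ and $W_l$ of order $n$, that satisfy three conditions.

1. $w$ is negligible at negative outer times. The mean part $\bar w$ is regular, with $\bar w_j$ negligible off $K_j$. Each $W_l$ is negligible off $\mathcal B_{1/4}$.
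2. $\widetilde W_l$ is regular at inner times.
3. At positive outer times, $W_l$ is regular, and is negligible on $\{|\sin z|\ge\lambda^\epsilon\delta\}$ for every $\epsilon>0$.

Write $w\in\mathcal X(Y)$ if in addition
$$W_l\prec Ya',\qquad\bar w_j\prec Ym_j,\qquad\text{where } m_j:=a'(\lambda_j/\lambda_n)^{1-\alpha/2}.$$

Where $|\sin z|\le\lambda^\epsilon\delta$, all normalized derivatives of $\Phi$ are $\prec\lambda^\epsilon\langle t\rangle/\tau$. So for $w\in\mathcal X(Y)$, at all times,
$$\text{the normalized derivatives of }\widetilde W_l\text{ of order }m\text{ are}\prec Ya'\delta^{-m/2}.\tag{4.8}$$

The class $\mathcal X$ is closed under $d_t$, $\nabla$, multiplication by $u[\theta]$ and $\nabla\theta$, and products. For the mean part of a product, note that $W_lW'_{-l}=\widetilde W_l\widetilde W'_{-l}$.

It is also closed under homogeneous multipliers, by Lemma 2. At inner times, expand $\widetilde W_l$ in modes $e^{iqz}$ and use the phases $l\chi+q\phi_n$, for which $|lP+qk|\approx\lambda_n(|l|+|q|)$. At positive outer times use the phase $l\phi_{n+1}$. There (4.7) gives $|k_{n+1}|\approx\mu_nt/\tau\gg\mu_n$ on $|\sin z|\le\frac12$.

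By (4.8), the first of these expansions is valid at all times, with bandwidths enlarged by $\delta^{-1/2}$. Let $\hat W_l(q)$ be the Fourier coefficients of $\widetilde W_l$ in $z$, and let $Q_l$ be the multiplier in $z$ with symbol
$$Q_l(q)=\big((lr+q)^2+l^2p^2\big)^{\alpha/2-1}.$$
We obtain
$$
u[W_le^{ilz'}]=e^{il(z'+\Phi)}\sum_qi(lP+qk)^\perp|k|^{\alpha-2}Q_l(q)\hat W_l(q)e^{iqz}+O_\prec(\delta^2\lambda_n^{\alpha-1}Ya').\tag{4.9}
$$

Our aim is to make $\mathcal Lw+u[w]\cdot\nabla w$ negligible, where
$$\mathcal Lw=Dw+u[w]\cdot\nabla\theta+\nu\Lambda^\beta w .$$
The operator $\mathcal L$ acts separately on $\bar w$ and on each harmonic $l$.

### Step 4: the quadratic term and the mean part

Let $w\in\mathcal X(Y)$ and $w'\in\mathcal X(Y')$. By (2.2), (2.3), (4.8) and (4.9),
$$u[w]\prec Y\mu_0a'\lambda_n^{\alpha-1},\qquad \nabla w'\prec Y'a'\lambda_n\delta^{-3/2}.$$
Since $St_p=\delta^{-3/2}$, this gives $\langle t\rangle u[w]\cdot\nabla w'\prec\delta^6YY'a'$. For levels $j<n$ use
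$$\mathbb E_j(u[w]\cdot\nabla w')=\nabla\cdot\mathbb E_j(u[w]w'),$$
where $\nabla$ costs only $\mu_j$. With (4.3) we conclude that
$$\langle t\rangle\,u[w]\cdot\nabla w'\in\mathcal X(\delta^6YY').\tag{4.10}$$

Next let $\bar w\in\mathcal X(1)$ be a mean part. We claim that level $i$ of $(\mathcal L-\partial_t)\bar w_j$ is $\prec\mu_0\delta^2Sm_i$ for all $i,j$. For levels $i\ge j$, where $m_i\ge m_j$, the contributions are as follows.

- $(D-\partial_t)\bar w_j$ and $\Lambda^\beta\bar w_j$ are $\prec\delta^9Sm_j$.
- For $l\le j$ and $l<n$, we have $u[\bar w_j]\cdot\nabla\theta_l\prec(S_{n-1}+\mu_0^2)m_j$.
- Since $k^\perp\cdot k=0$, we have $u[\bar w_n]\cdot\nabla\theta_n\prec m_n\lambda_n^{\alpha-2}\mu_n\mu_{n-1}a_n\prec\delta^9Sm_n$.
- For $i>j$, the term $u[\bar w_j]\cdot\nabla\theta_i$ is of level $i$ and is $\prec\mu_0(\lambda_j/\lambda_i)^{\alpha/2}S_im_i$.

Levels $i<j$ come only from $\nabla\cdot(u_j\bar w_j+u[\bar w_j]\theta_j)$. They are
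$$\prec\mu_iv_jm_j=\Delta_i(\lambda_i/\lambda_j)^{\alpha/2}S_jm_i.$$
The claim now follows from (4.3).

Consequently, if $\langle t\rangle\bar F\in\mathcal X(Y)$ is a mean part, then $\bar w=\int_{-2t_p}^t\bar F$ lies in $\mathcal X(Y)$ and satisfies
$$\langle t\rangle(\mathcal L\bar w-\bar F)\in\mathcal X(\delta^{1/3}Y).\tag{4.11}$$

### Step 5: free streaming

By (4.4), (4.6), (4.8) and (4.9), for $We^{ilz'}\in\mathcal X(Y)$ we have
$$
\mathcal L(We^{ilz'})=e^{il(z'+\Phi)}\mathcal L_l\widetilde W+O_\prec(\delta^2SYa'),\qquad \mathcal L_l=\partial_t+il\Omega\sin z\,(1-Q_l).\tag{4.12}
$$
Put $a=Ya'$ and $\mathcal T=\partial_t+il\Omega\sin z$. Suppose $\langle t\rangle Fe^{ilz'}\in\mathcal X(Y)$, and let $V=\int_{-2t_p}^tF$. Then $\widetilde V=e^{-il\Phi}V$ solves $\mathcal T\widetilde V=\widetilde F$, and we write $\widetilde V=\mathcal T^{-1}\widetilde F$. We claim:

(i) $Ve^{ilz'}\in\mathcal X(Y)$.

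(ii) $\widetilde V\prec a\delta/(\delta+|\sin z|)$. At inner times, $\tau\partial_t\widetilde V$ obeys the same bound.

(iii) The Fourier coefficients $\hat V(q)$ of $\widetilde V$ with $|q|\le1/\delta$ are negligible at outer times.

Fix $\epsilon>0$. On $|\sin z|\ge\lambda^\epsilon\delta$, the function $\widetilde F$ is regular and is negligible at outer times. Repeated integration by parts in time gives there
$$
\widetilde V=\sum_{j<m}(-1)^j(il\Omega\sin z)^{-j-1}\partial_t^j\widetilde F+O_\prec(a\lambda^{-m\epsilon}).
$$
So $\widetilde V$ has the same two properties there, and it obeys (ii).

On $|\sin z|\le\lambda^\epsilon\delta$, the normalized derivatives of $\langle t\rangle F$ of order $m$ are $\prec a\lambda^{m\epsilon}$ at all times. The same then holds for $V$ and, at inner times, for $\widetilde V$. Since $\epsilon$ is arbitrary, (i) and (ii) follow.

For (iii), write $2\pi\hat V(q)=\int e^{-i(l\Omega t\sin z+qz)}V\,dz$. At positive outer times $V$ is regular, and is negligible unless $|\sin z|\le\frac12$. On that set the $z$-derivative of the phase has size $\approx St\gg1/\delta$. Integration by parts in $z$ gives (iii).

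### Step 6: inverting $\mathcal L_l$

It suffices to treat $l\ge1$; negative $l$ follow by conjugation. Since $r\simeq|p|\simeq2^{-1/2}$, the symbol $1-Q_l(q)$ is bounded away from zero unless $(l,q)=(1,0)$. Also $Q_l(q)\le C/(1+|q|)$. For the exceptional mode, (4.5) gives at inner times
$$1-Q_1(0)=\Gamma t/|\Omega|+O_\prec(\delta^2).\tag{4.13}$$

Let $\Pi$ project onto the modes $|q|\le1/\delta$. If $l\ge2$, put $\Pi'=\Pi$ and $B=0$. If $l=1$, let $\Pi'$ be $\Pi$ without the mode $q=0$. In that case let $I(t,\xi)$ be the $z$-average of $\mathcal T^{-1}\widetilde F$, and put
$$
B=|\Omega|\int_0^te^{\Gamma(t'^2-t^2)/2}I(t')\,dt',\qquad\text{so that}\qquad\partial_tB+\Gamma tB=|\Omega|I .\tag{4.14}
$$
By (ii) and (iii), $I\prec\delta a$ and $I$ is negligible at outer times. So $B\prec a$, and $B$ is regular at inner times. Splitting the integral at $t/2$ shows that $B$ is negligible at outer times. Define
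$$
\widetilde V=\mathcal T^{-1}(\widetilde F-\partial_tB),\qquad U=(1-Q_l)^{-1}Q_l\Pi'\widetilde V,\qquad\widetilde W=\widetilde V+U+B .
$$
By (ii), $\|\widetilde V\|_{L^1_z}\prec\delta a$. Summing Fourier coefficients shows that $U$ and $\tau\partial_tU$ are $\prec\delta a$. By (iii), $U$ is negligible at outer times. Thus $\widetilde We^{il(z'+\Phi)}\in\mathcal X(Y)$. A direct computation gives
$$
\mathcal L_l\widetilde W-\widetilde F=\partial_tU-il\Omega\sin z\,Q_l(1-\Pi)\widetilde V+\mathbf 1_{l=1}\,i\Omega\sin z\,\big[(1-Q_1(0))B-Q_1(0)\hat V(0)\big].\tag{4.15}
$$

The first term is $\prec\delta a/\langle t\rangle$.

For the second term, the symbol of $Q_l(1-\Pi)$ has total variation $O(\delta)$. Its commutator with $\sin z$ therefore maps $L^1_z$ to $L^\infty_z$ with norm $O(\delta)$. Also $\sin z\,\widetilde V\prec\delta a$. By (2.2), the second term is $\prec\delta^2Sa\prec\delta^{1/2}a/\langle t\rangle$.

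The third term is negligible at outer times. At inner times we use the Bessel function $J_0$. The function $\mathcal J(y)=\int_y^\infty J_0$ satisfies $\mathcal J(0)=1$ and $|\mathcal J(y)|\le C(1+y)^{-1/2}$. Integrating by parts, the $z$-average of $\mathcal T^{-1}\partial_tB$ is
$$
\int_0^{t+2t_p}J_0(|\Omega|t')\,\partial_tB(t-t')\,dt'=\frac{\partial_tB}{|\Omega|}+O_\prec\Big(\frac a{S\tau^2}\Big(\frac\tau S\Big)^{1/2}\Big)=\frac{\partial_tB}{|\Omega|}+O_\prec(\delta^{3/2}a).
$$
This is the Landau damping term. By (4.14), $\hat V(0)=\Gamma tB/|\Omega|+O_\prec(\delta^{3/2}a)$. By (4.13), the bracket in (4.15) is then $\prec\delta^{3/2}a$. So the third term is also $\prec\delta^{1/2}a/\langle t\rangle$.

Together with (4.11) and (4.12), this proves:
$$
\text{if }\langle t\rangle F\in\mathcal X(Y),\text{ there is }w\in\mathcal X(Y)\text{ with }\langle t\rangle(\mathcal Lw-F)\in\mathcal X(\delta^{1/3}Y).\tag{4.16}
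$$

### Step 7: the nonlinear pulse

Run Step 6 with $l=1$ and $F=0$, but use the homogeneous solution of the equation in (4.14):
$$B=B_0e^{-\Gamma t^2/2},\qquad B_0=a'\sqrt{e/(8\pi)}\;\zeta(\xi).$$
Here $0\le\zeta\le1$ is a regular cutoff supported in $\mathcal B_{1/4}$ and equal to $1$ on $\mathcal B_{1/8}$. Adding the complex conjugate gives a real $w^{(0)}\in\mathcal X(1)$ with $\langle t\rangle\mathcal Lw^{(0)}\in\mathcal X(\delta^{1/3})$. At positive outer times, up to negligible terms,
$$
W_1^{(0)}=-\int_{\mathbb R}e^{i\Omega t\sin z}\,\partial_tB\,dt=i\sqrt{2\pi}\,B_0\,ye^{-y^2/2},\qquad y=\frac{\Omega\sin z}{\sqrt\Gamma}.\tag{4.17}
$$

Now correct the residual repeatedly, using (4.16) and (4.10). This gives real $w^{(m)}\in w^{(0)}+\mathcal X(\delta^{1/3})$ with
$$\langle t\rangle\big(\mathcal Lw^{(m)}+u[w^{(m)}]\cdot\nabla w^{(m)}\big)\in\mathcal X(\delta^{(m+1)/3}).$$
Harmonics $|l|\ge2$ are created only by the quadratic term, so by induction they are $\prec\delta^6a'$. By (I) and (4.8), the exponents in the derivative bounds do not depend on $m$. Principle (III) gives $w$, and (a) follows.

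The time $t_p$ is an outer time. So $w(t_p)$ is regular, and its level $n+1$ is negligible off
$$K_{n+1}=\{\xi\in\mathcal B_{1/4},\ |\sin z|\le\delta^{1/2}\}.$$
Near this set, $\partial_n\theta_n\ll a_n$ and $|\partial_n|^\alpha\theta_n\simeq A\cos z$. By (4.7), $h_n\simeq p|k|^2$ and $k\cdot k_{n+1}\simeq A|k|^{\alpha+2}p\,t_p\cos z$. This gives (3.1) and proves (b).

The bounds in (c) follow from (4.17). To find the physical point, carry $\xi_*$ by the background flow up to time $t_p$. Then move $x$ by $O_\prec(1/\lambda_n)$ along $k$ until $|y|=1$. Both operations change $\xi$ by $o(1)$. ∎

## 5. One cycle

### 5.1. Scales and states

Choose the following constants, in this order.

- $\sigma\in(\beta,\alpha-\gamma)$.
- An integer $M$ with $(M-2)\sigma\ge20$.
- $b>1$ with $b\beta+b-1<\sigma$ and $b-1<\min(\sigma/2,\ \alpha-\sigma-\gamma)$.
- $\rho>0$ defined by $b\rho\,(\alpha(2M-1)-2)=(\alpha-\sigma)(b-1)$. Then $(2M-1)b\rho<b-1$.
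- An even $N\ge4$ with $40\,b^{-N/2}\le\rho$.
- $\eta>0$ with $(4N+8)\eta\le\rho\,b^{-N/2}$.

Put $E=\lambda^\eta$, $R=\lambda^\rho$, $R'=R^b$, and $\ell_j=\lambda^{b^{\lceil j/2\rceil-N/2}}$. For $1\le j\le N+2$ define
$$
(\lambda_j,S_j)=\begin{cases}(\ell_j,\ \ell_j^\sigma),&j\text{ even},\\ (\ell_j^{1-M\rho},\ \ell_j^{\sigma-\rho}),&j\text{ odd},\end{cases}\qquad a_j=S_j\lambda_j^{-\alpha}.
$$
Thus $\lambda_N=\lambda$, and replacing $\lambda$ by $\lambda^b$ shifts $j$ by two. Put
$$
\mu_0=\ell_0^{1+\rho},\qquad\Delta_j=\ell_j^{\rho/2}E^{2(N-j)}\ \ (1\le j<N),\qquad\Delta_N=E,\qquad T=\frac{\lambda_{N+1}}{\lambda S_N}=\lambda^{b-1-\sigma}R'^{-M}.
$$
Comparing exponents, we find for $2\le j\le N+2$
$$
\lambda_j/\lambda_{j-1}\gg\ell_j^{(M-1)\rho},\qquad a_{j-1}/a_j\ge\ell_j^{19\rho},\qquad S_j/S_{j-1}\ge\ell_j^\rho .\tag{5.1}
$$
We also have
$$
\begin{gathered}
a_{N+1}/a_N=R'^{\,1-\alpha(M-1)},\qquad E^2\Delta_j\le\ell_j^\rho,\qquad E^2\mu_0\le R^{1/20},\qquad\lambda_1/\mu_0\ge\ell_0^{(M-2)\rho},\\
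\lambda^{b\beta}T\ll1,\qquad R^2T\ll1,\qquad R'T^b\ll T .
\end{gathered}\tag{5.2}
$$

A *state at scale $\lambda$* is a time-independent real profile with $N$ phases, nested sets $K_j$ as in §2.4, and a physical marked point, satisfying the conditions below. Here $L=\log\lambda$, and $(C_m)$ is a fixed sequence specified later.

**(S1)** $\theta_j$ is supported in $K_j$. The normalized derivatives of order $m\ge0$ of $\theta$ and of the phases are at most $C_m\lambda^2$.

**(S2)** $|\theta_0|\le\mu_0$ and $|\partial_j\theta_j|\le La_j$. On $K_j^1$, $L^{-1}\le|k_j|/\lambda_j\le L$. On $K_{j+1}^1$, $|h_j|\le\lambda_{j+1}/(v_jRT)$.

**(S3)** $|\partial_N\mathbb H\theta_N|\le a_N/R$. At the marked point, the three ratios $2|c_N|/a_N$, $|k_N|/\lambda_N$ and $\big||\partial_{N-1}|^\alpha\theta_{N-1}\big|/a_{N-1}$ lie in $[\frac12,2]$.

**Proposition 5.** *For all large $\lambda$ and every state at scale $\lambda$, there are a time $t_*\in[C^{-1}T,CT]$ and a moderate solution $\Theta$ of (1.1) on $[0,\frac32t_*]$ with negligible force. Up to negligible errors, $\Theta(0)$ is the realization of the given state and $\Theta(t_*)$ is the realization of a state at scale $\lambda^b$. If $\theta_0$ and $\theta_0'$ are the zeroth levels of the two states, then*
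$$\sup_t\|\Theta(t)-\theta_0\|_{C^\gamma}+\|\theta_0'-\theta_0\|_{C^\gamma}\ll1 .\tag{5.3}$$
*All bounds are uniform over states.*

### 5.2. Proof of Proposition 5

Throughout, links $1,\dots,N-1$ are frozen with age $RT$, and $\tau_0=RT$. The bandwidths are enlarged by $E$ twice, and the bandwidth of level $j\ge1$ always stays below $\ell_j^\rho$. The inequalities between scales in (3.4) and (4.1) then follow from (5.1), (5.2) and the values given below. We join consecutive pieces by (IV).

*First pulse.* Apply Proposition 3 on $[0,T]$ with no active link. Then apply Proposition 4, centred at time $2t_p$, with
$$n=N,\qquad\delta=R^{-1/2},\qquad\omega\approx1/T=S_N\lambda/\lambda_{N+1},\qquad a'=a_{N+1}.$$
The harmonic bound in (4.1) and the first two conditions in (4.2) follow from (S3) and Proposition 3. The angle in (4.2) is $\prec1/(S_{N-1}RT)=\lambda/\lambda_{N+1}\ll1$.

From now on, measure time from the centre of this pulse. Let $\mathsf c=H_Nv_N$, computed with the values in Proposition 4(b). By (S3), $\mathsf c$ is within a constant factor of $\lambda S_N$.

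*Short stretch.* Let $\ell\approx\lambda R'^{M-1}$ be a number to be fixed below, and put $t_a=\ell/\mathsf c$. Then $t_p\ll t_a\ll T$. Apply Proposition 3 on $[t_p,2t_a]$ with link $N$ active. By (3.2), $|k_{N+1}|\simeq\mathsf ct$. At time $t_a$, level $N+1$ has frequency $\ell$ and, by (5.2), shear rate $a_{N+1}\ell^\alpha\approx R'S_N$.

*Second pulse.* Apply Proposition 4, centred at $t_a$, with
$$n=N+1,\qquad\delta=R'^{-1/2},\qquad\omega\approx1/t_a\approx R'^{-M}a_{N+1}\ell^\alpha,\qquad a'=a_{N+2}.$$
The marked point is the one supplied by the first pulse, carried by the flow. There $2|c_{N+1}|\simeq a_{N+1}$, and the rest of (4.2) follows from (3.1). By Propositions 4(c) and 3(d), the higher harmonics have relative size $\prec R^{-3}\le\delta^2$. The pulse time is $t_p'\approx R'^{3/4-M}t_a\ll t_a$. By Proposition 4(a), link $N$ remains active.

*Long stretch.* Let $t_b=\lambda_{N+1}/\mathsf c$, which is within a constant factor of $T$. Apply Proposition 3 on $[t_a+t_p',2t_b]$, with links $N$ and $N+1$ active and of ages $t_a$ and $t_p'$. At time $t_b$, (3.2) gives $|k_{N+1}|\simeq\lambda_{N+1}$ and
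$$
\frac{|k_{N+2}|}{|k_{N+1}|}\simeq\frac{a_{N+1}\ell^2}{\sqrt2\,\mathsf c}\int_\ell^{\lambda_{N+1}}y^{\alpha-2}\,dy .\tag{5.4}
$$
The initial value of this ratio is $\approx R'^{3/4}$ and is absorbed in the error.

For $\ell\le\lambda_{N+1}/2$, the right side of (5.4) lies between $C^{-1}$ and $C\log\lambda$ times $a_{N+1}\ell^{1+\alpha}/(\lambda S_N)$. This last quantity equals $R'^M$ when $\ell=\lambda R'^{M-1}$. By the intermediate value theorem, we can fix $\ell\approx\lambda R'^{M-1}$ so that the right side of (5.4) is exactly $R'^M$. Then $|k_{N+2}|\simeq\lambda_{N+2}=\lambda^b$ at time $t_b$. In the original time variable, $t_*=2t_p+t_b$.

*Return to a state.* At time $t_b$ we have a layered profile with $N+2$ levels. We perform three operations.

1. Multiply each $\theta_j$ by a cutoff of order $j-1$ that equals $1$ on $K_j$ and is supported in $K_j^{1/E}$. This is a negligible change.

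2. Substitute $z_1=Z_1^0(x)$ and $z_2=Z_2^0(x)$, and call this substitution $\iota$. Merge levels $0,1,2$ and renumber the others. The realization is unchanged. The profile and the remaining phases depend on $z_1$ only near $K_1$, and on $z_2$ only near $K_2$. So they are now regular with $x$-bandwidth $\mu_2$. Every bandwidth is at most $1/E$ times the one prescribed for a state at scale $\lambda^b$.

3. In the variables normalized by the bandwidths for scale $\lambda^b$, convolve the profile and the phases with $\varrho(y)\zeta_0(y/E^{1/2})$. Here $\varrho$ is a fixed real Schwartz function with integral $1$ and vanishing higher moments, and $\zeta_0$ is a fixed cutoff equal to $1$ near $0$. Each derivative in these variables gains a factor $1/E$, so by Taylor's formula the change is negligible.

After the convolution, normalized derivatives of order $m$ are at most $C_m'$ times the sup norm before it. The constants $C_m'$ depend only on $\varrho$, $\zeta_0$ and $N$, and we require $C_m\ge C_m'$. Those sup norms are at most $C_0\lambda^2+O_\prec(\lambda^b)\le\lambda^{2b}$. This gives the derivative bounds in (S1), with the same sequence $(C_m)$.

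Let $K_j'=\iota^{-1}(K_{j+2}^{\,r})$ with $r=E^{-1/4}$. Near these sets, a displacement $O(E^{1/2})$ in the new metric is $\prec E^{-1/2}$ in the old one. So $K_j'$ contains the support of the new level $j$. Also $\iota$ maps $(K_j')^1$ into $K_{j+2}^{2r}$, where Proposition 3 applies.

For $j\le N$, the bounds on $|\partial_j\theta_j|$ and $|k_j|$ have changed by factors $1+o(1)$. These are absorbed because $L$ is replaced by $bL$. For the two new levels, the bounds follow from Proposition 4(c), Proposition 3 and (5.4). By (3.3), at time $t_b$ every link satisfies
$$h_j\prec\frac{\lambda_{j+1}}{v_jT}\ll\frac{\lambda_{j+1}}{v_jR'T^b}.$$
The new zeroth level is $\prec E^2\mu_0\ll\mu_0^b$. This proves (S2).

As the new marked point, take the one supplied by the second pulse, carried by the flow. By Propositions 3 and 4, the three ratios in (S3) are $\simeq1$ there. The higher harmonics have relative size $\prec R'^{-3}$. This proves (S3).

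It remains to prove (5.3). Throughout the cycle, level $j\ge1$ is $\prec a_j$ and its gradient is $\prec a_j\lambda_j$, with the scales of §5.1. So its realization has $C^\gamma$ norm
$$\prec a_j\lambda_j^\gamma\le\ell_j^{\,\sigma-\alpha+\gamma+M\rho}\ll1 .$$
By Propositions 3(a) and 4(a), level $0$ changes in $C^1$ by $\prec R^{1/5}(T+a_{N+1})\ll1$. ∎

## 6. Proof of Theorem 1

Let $\zeta\in C_c^\infty(-1,1)$ satisfy $0\le\zeta\le1$ and $\zeta(0)=1$. Put
$$
\phi_j=\lambda_j\sin x_2,\qquad K_j=\{|x_2|\le1\},\qquad\theta=\zeta(x_2)\,(a_{N-1}\cos z_{N-1}+a_N\cos z_N),
$$
and mark the point over $x=0$. All $h_j$ vanish. Fix the constants $C_m\ge C_m'$ large enough in terms of $\zeta$. Then this is a state for every large $\lambda$.

Starting from it, apply Proposition 5 successively at the scales $\lambda^{(i)}=\lambda^{b^i}$, $i\ge0$, and join the pieces by (IV). The $i$-th cycle lasts at most $C(\lambda^{(i)})^{-\sigma/2}$. So the starting times $t^{(i)}$ increase to a finite limit $T_*$, and $T_*<\varepsilon$ if $\lambda$ is large.

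We obtain a smooth solution $\theta$ of (1.1) on $[0,T_*)$. For all $m'$ and $A$, its force satisfies
$$
\|f\|_{C^{m'}([t^{(i)},t^{(i+1)}]\times\mathbb T^2)}\le C_{m',A}\,(\lambda^{(i)})^{-A},
$$
with constants independent of $i$ and $\lambda$. Hence every derivative of $f$ tends to $0$ as $t\uparrow T_*$, and $f$ extends smoothly by zero. For large $\lambda$ we have $\|f\|_{C^m}<\varepsilon$.

The first state has zeroth level $0$. Summing (5.3) over the cycles gives $\sup_t\|\theta(t)\|_{C^\gamma}<\varepsilon$ for large $\lambda$.

Finally, in any state $\nabla\theta=k_N\partial_N\theta_N+o(a_N\lambda_N)$. Moving $x$ by $O(1/\lambda_N)$ from the marked point lets $Z_N^0$ take any value, while the other coordinates move by $o(1)$. By (S3),
$$
\|\nabla\theta(t^{(i)})\|_{L^\infty}\ge\tfrac18\,(\lambda^{(i)})^{1-\alpha+\sigma}\longrightarrow\infty .\qquad∎
$$

## References

1. L. Alpöge, T. Buckmaster, M. P. Coiculescu, *Extending the Córdoba–Martínez-Zoroa IPM blow-up to uniformly space-time smooth forcing*, arXiv:2609.16470.
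2. L. Caffarelli, A. Vasseur, *Drift diffusion equations with fractional diffusion and the quasi-geostrophic equation*, Ann. of Math. 171 (2010).
3. P. Constantin, G. Iyer, J. Wu, *Global regularity for a modified critical dissipative quasi-geostrophic equation*, Indiana Univ. Math. J. 57 (2008).
4. P. Constantin, A. Majda, E. Tabak, *Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar*, Nonlinearity 7 (1994).
5. P. Constantin, A. Tarfulea, V. Vicol, *Long time dynamics of forced critical SQG*, Comm. Math. Phys. 335 (2015).
6. P. Constantin, J. Wu, *Regularity of Hölder continuous solutions of the supercritical quasi-geostrophic equation*, Ann. Inst. H. Poincaré Anal. Non Linéaire 25 (2008).
7. D. Córdoba, Ó. Domínguez, J. Lucas-Manchón, L. Martínez-Zoroa, *Blow-up at finite time for the generalized SQG equations in the Sobolev well-posedness regime*, arXiv:2608.17192.
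8. D. Córdoba, L. Martínez-Zoroa, *Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source*, arXiv:2410.22920.
9. M. Coti Zelati, V. Vicol, *On the global regularity for the supercritical SQG equation*, Indiana Univ. Math. J. 65 (2016).
10. M. Dabkowski, A. Kiselev, L. Silvestre, V. Vicol, *Global well-posedness of slightly supercritical active scalar equations*, Anal. PDE 7 (2014).
11. M. Dai, *Finite-time blowup for 2D unforced IPM*, arXiv:2610.06712.
12. S. He, A. Kiselev, *Small-scale creation for solutions of the SQG equation*, Duke Math. J. 170 (2021).
13. L. Hörmander, *Pseudo-differential operators*, Comm. Pure Appl. Math. 18 (1965).
14. A. Kiselev, F. Nazarov, A. Volberg, *Global well-posedness for the critical 2D dissipative quasi-geostrophic equation*, Invent. Math. 167 (2007).
15. A. Kiselev, L. Ryzhik, Y. Yao, A. Zlatoš, *Finite time singularity for the modified SQG patch equation*, Ann. of Math. 184 (2016).
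16. O. Lazar, L. Xue, *Regularity results for a class of generalized surface quasi-geostrophic equations*, J. Math. Pures Appl. 130 (2019).
17. L. Meshalkin, Ya. Sinai, *Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid*, J. Appl. Math. Mech. 25 (1961).
18. OpenAI, *Finite time blowup for the Euler equation*, preprint (2026).
19. E. Polyachenko, I. Shukhman, M. Karp, *Landau damping of disturbances in nearly inviscid inflectional shear flows*, arXiv:2601.07656.
20. R. Scott, D. Dritschel, *Numerical simulation of a self-similar cascade of filament instabilities in the surface quasigeostrophic system*, Phys. Rev. Lett. 112 (2014).
21. F. Zheng, *Finite-time blowup of the IPM equation from smooth initial data without forcing*, arXiv:2610.06544.
22. A. Zlatoš, *Local regularity and finite time singularity for the generalized SQG equation on the half-plane*, arXiv:2305.02427.
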